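\documentclass[11pt]{amsart}
\usepackage[text={450pt,575pt},headheight=9pt,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bfg}{\mathbf g}
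\newcommand{\bfm}{\mathbf m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\wt}{\operatorname{wt}}

\title[Undecidability of toric smoothability]{Undecidability of Smoothability for Affine Terminal Gorenstein Toric Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every sufficiently large dimension, no algorithm decides whether an affine terminal Gorenstein toric variety is smoothable. The varieties we use are unobstructed, and they are cyclic quotients of a single toric variety. Their smoothings are governed by orders of vanishing, which we force to solve a given Diophantine equation.
\end{abstract}

\maketitle

\section{Introduction}

A variety is \emph{smoothable} if it is the special fibre of a flat one-parameter family whose other fibres are smooth. An affine Gorenstein toric variety $X_P$ is determined by a lattice polytope $P$, and a basic aim of toric deformation theory is to read off from $P$ whether $X_P$ is smoothable. This is the local part of the programme of constructing Fano manifolds by smoothing toric varieties; see \cite{CFP22,CHP24}.

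In dimension three there are good answers. By Altmann's description of the versal deformation \cite{Alt97}, an isolated singularity $X_P$ is smoothable exactly when the polygon $P$ is a Minkowski sum of primitive segments and unimodular triangles. For an arbitrary polygon, Corti, Filip and Petracci conjectured that the smoothing components correspond to the $0$-mutable Laurent polynomials with Newton polygon $P$, which can be listed explicitly \cite{CFP22}. Filip constructed formal smoothings from these polynomials \cite{Fil26a}. In arbitrary dimension, he classified the components of the equivariant deformation space in the multiples of one primitive degree by Minkowski decompositions \cite{Fil26b}.

The mildest singularities in this class are the terminal ones, for which the only lattice points of $P$ are its vertices. Filip and Zalar proved that they are unobstructed up to dimension four \cite{FZ26}. They proposed them as the endpoints of mutations in a higher-dimensional version of the theory. It is thus natural to ask which terminal Gorenstein toric varieties are smoothable.

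Our main result is that this question has no effective answer: \emph{for every sufficiently large $d$, no algorithm decides from $P$ whether a $d$-dimensional affine terminal Gorenstein toric variety $X_P$ is smoothable}; see Corollary~\ref{cor undecidable}. More precisely, for every recursively enumerable set $E$ of positive integers, we construct an affine toric variety $X$ and a subgroup $\CC^*$ of its torus with the following properties. All the quotients $X/\mu_m$ by the finite subgroups of $\CC^*$ are terminal, Gorenstein and unobstructed, and
\[
X/\mu_m\text{ is smoothable}
\quad\Longleftrightarrow\quad
m\text{ divides an element of }E;
\]
see Theorem~\ref{th main}. It makes no difference whether one smooths the affine variety, its analytic germ at the fixed point, or the completed local ring.

This limits what mirror symmetry can provide for toric singularities. In high dimension, no finitely checkable condition on Minkowski decompositions or on Laurent polynomials characterises smoothability. The dimension that we obtain is large, and we have not tried to minimise it. In particular, our result says nothing about dimensions three and four, nor about projective varieties.

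Since the examples are unobstructed, the phenomenon differs from Murphy's law \cite{Vak06}, where arbitrary equations are placed in the base of a versal deformation. Here the difficulty is to know which arcs in an infinite-dimensional smooth base have smooth generic fibre. This depends on the relative orders of vanishing of the deformation parameters, as Examples~\ref{ex path} and~\ref{ex path two} show.

The proof passes through an elementary problem. We are given squarefree monomials $g_j$ and a list of sets $I$ of indices. We ask for perturbations $h_j\equiv g_j \pmod t$ such that, for each $I$ in the list, the $h_j$ with $j\in I$ have no common zero near the origin when $t\neq0$. Some conditions of this kind force $h_j$ to be a binomial $g_j-t^{c_j}$, up to units. Others impose linear inequalities on the exponents $c_j$. A third kind forces a function to be invertible on an annulus $zz'=t^c$. Such a function has an integral winding number $n$, and its orders at the two ends of the annulus differ by $nc$. These products suffice to express every Diophantine equation.

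To make the problem geometric, we construct a toric variety $Z$ with a flat map to an affine space. Its singular points lie over the coordinate subspaces given by the sets $I$. We let $X$ be the pullback of $Z$ along the monomial map $(g_j)$. Every deformation of $X$ is obtained by perturbing its equations, and a smoothing has to miss the singular locus of $Z$. Finally, dividing by $\mu_m$ forces one winding number to be a multiple of $m$. This lets us vary the input without changing the dimension.

Several ingredients are borrowed. Realising a toric variety as a complete intersection in the toric variety of a Cayley polytope is Altmann's method \cite{Alt95}. The depth argument in Lemma~\ref{lem tangent} follows Schlessinger \cite{Sch71}, and smoothings of quotients by groups acting freely on the general fibre are modelled on \cite{KSB88}. The description of invertible functions on a non-archimedean annulus is classical; see \cite{BPR13}. Using exponents of units to represent integers is an idea from work on Hilbert's tenth problem for rings of functions \cite{Den78,LP95}. For other undecidable problems in algebraic geometry, see \cite{Poo14}.

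Section~\ref{sec prelim} fixes notation and states the results that we quote. Section~\ref{sec monomials} encodes Diophantine equations in perturbations of monomials. Section~\ref{sec toric} constructs the toric varieties and describes their deformations. The main theorem is proved in Section~\ref{sec main}.

\section{Preliminaries}\label{sec prelim}

\subsection{The setup}

All varieties are defined over $\CC$. Let $\widetilde N$ be a lattice with dual $\widetilde M$, let $R^*\in\widetilde M$ be primitive, and let $P$ be a lattice polytope spanning the affine hyperplane $(R^*=1)$. If $\sigma$ is the cone over $P$, we put
\[
X_P:=\Spec\CC[\sigma^\vee\cap\widetilde M].
\]
Like every normal toric variety, $X_P$ is Cohen--Macaulay. It has trivial dualising sheaf and a unique torus-fixed point $0$. It is terminal exactly when $P$ is \emph{empty}, meaning that every lattice point of $P$ is a vertex; see \cite[Theorem~9.2.9 and Proposition~11.4.12]{CLS11}. For a polytope $Q$ and a linear form $\nu$, we write
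\[
\eta_Q(\nu):=-\min_{v\in Q}\langle v,\nu\rangle .
\]
This is additive under Minkowski sums of polytopes.

\subsection{Deformations and smoothings}\label{sub smoothings}

We denote by $T^1_X$ the module of first-order deformations of a scheme $X$. If $X$ is a variety, then $T^1_X=\Ext^1(\Omega_X,\cO_X)$. Let $A'\to A$ be a small extension of local Artinian $\CC$-algebras with one-dimensional kernel. If a deformation of $X$ over $A$ lifts to $A'$, then $T^1_X$ acts transitively on the isomorphism classes of its liftings. We call $X$ \emph{unobstructed} if liftings always exist. The statement about liftings also holds for a completed local ring $\widehat\cO_{X,0}$ of an affine variety, with $T^1_X\otimes\widehat\cO_{X,0}$ in place of $T^1_X$. We refer to \cite{Ser06} for this material.

\begin{definition}
Let $X=X_P$.
\begin{enumerate}
\item A \emph{smoothing} of $X$ is a flat morphism of finite type from a scheme to a smooth curve, with one fibre isomorphic to $X$ and all other fibres smooth.
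\item A \emph{formal smoothing} of $(X,0)$ is a complete local Noetherian $\CC[[t]]$-algebra $\cB$, flat over $\CC[[t]]$, such that $\cB/t\cB\cong\widehat\cO_{X,0}$ and $\cB[1/t]$ is regular.
\end{enumerate}
\end{definition}

A smoothing of $X$ gives a smoothing of the analytic germ $(X,0)$. Since analytic local rings are excellent, the completion of the latter is a formal smoothing. We shall construct smoothings in the strongest of these senses and exclude them in the weakest.

We use two purity theorems. First, the exceptional locus of a birational morphism onto a smooth variety has pure codimension one \cite[1.40]{Deb01}. Second, a finite surjective morphism from a normal integral Noetherian scheme to a regular scheme is \'etale if it is \'etale in codimension one \cite[X.3.1]{SGA1}.

\subsection{Diophantine sets}

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich; see \cite{Mat70,Dav73}]\label{th DPRM}
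For every recursively enumerable set $E\subset\ZZ_{>0}$, there is a polynomial $\Phi\in\ZZ[n_1,\dots,n_r]$ such that $E$ is the set of first coordinates of the zeros of $\Phi$ in $\ZZ_{>0}^r$.
\end{theorem}

\section{Perturbations of monomials}\label{sec monomials}

\subsection{Monomial data}

\begin{definition}
A \emph{monomial datum} consists of a finite set $\cY$ of variables, a finite set $J$ of \emph{labels}, a squarefree monomial $g_j\neq1$ in $\cY$ for each $j\in J$, and a set $\cF$ of nonempty subsets of $J$.

Let $\Lambda$ be $\CC$ or a polynomial ring $\CC[\tau]$. Put $R_\Lambda:=\Lambda[[\cY,t]]$ and $R:=R_\CC$. A \emph{perturbation over $\Lambda$} is a family $h=(h_j)_{j\in J}$ in $R_\Lambda$ with $h_j\equiv g_j\pmod t$. It \emph{separates} $I\subset J$ if the ideal $(h_j\mid j\in I)$ contains a power of $t$.
\end{definition}

We extend a function $\omega\colon\cY\to\QQ$ additively to Laurent monomials in $\cY$ and $t$, with $\omega(t)=1$. The next lemma is the standard lifting of a transverse tropical intersection.

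\begin{lemma}\label{lem zeros}
Let $f_k=\bfm_kU_k-\bfm'_kU'_k$ be finitely many elements of $R$, where $\bfm_k,\bfm'_k$ are monomials in $\cY$ and $t$, and $U_k,U'_k$ are units. Suppose that the Laurent monomials $(\bfm_k/\bfm'_k)|_{t=1}$ are multiplicatively independent. Let $\omega\colon\cY\to\QQ_{>0}$ satisfy $\omega(\bfm_k)=\omega(\bfm'_k)$ for all $k$. Then, for some $e\geq1$, there is a local homomorphism $R\to\CC[[s]]$ which kills every $f_k$, sends $t$ to $s^e$, and sends each $y\in\cY$ to a series of order $e\,\omega(y)$. In particular, the ideal generated by the $f_k$ contains no power of $t$.
\end{lemma}

\begin{proof}
Choose $e$ such that $e\omega$ is integral. The substitution $t=s^e$, $y=s^{e\omega(y)}\zeta_y$ maps $R$ to $\CC[\zeta][[s]]$. It sends $f_k$ to $s^{e\omega(\bfm_k)}\phi_k$, where
\[
\phi_k\equiv U_k(0)\,\bfm_k(\zeta,1)-U'_k(0)\,\bfm'_k(\zeta,1)\pmod s.
\]
Independent characters define a smooth surjective homomorphism of tori. Hence these binomials have a common zero in $(\CC^*)^{\cY}$ at which their differentials are independent. By Hensel's lemma, it lifts to a common zero of the $\phi_k$ in $(\CC[[s]]^*)^{\cY}$.
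\end{proof}

\begin{example}\label{ex path}
Let $(g_1,g_2,g_3)=(y_1y_2,\,y_2y_3,\,y_3y_4)$, and let $\cF$ consist of $I=\{1,2,3\}$. The perturbation $h_j=g_j-t^{c_j}$ separates $I$ if and only if
\[
c_2\geq c_1+c_3.
\]
Indeed, the ideal $(h_1,h_2,h_3)$ contains $t^{c_1+c_3}-t^{c_2}y_1y_4$, which proves sufficiency. If $\theta:=c_2/(c_1+c_3)<1$, apply Lemma~\ref{lem zeros} with
$\omega=\bigl((1-\theta)c_1,\theta c_1,\theta c_3,(1-\theta)c_3\bigr)$.
\end{example}

We next show how separation forces a perturbation to have this binomial shape.

\begin{lemma}\label{lem annulus}
Let $\Lambda'$ be a domain, let $c\geq1$, and put $A:=\Lambda'[[z,z',t]]/(zz'-t^c)$. Then $A$ is a domain. Every $f\in A$ which divides a power of $t$ is a unit multiple of $t^\alpha z^n$ for a unique pair $(\alpha,n)\in\ZZ^2$. If $t$ divides $f$, then $\alpha>0$ and $\alpha+cn>0$.
\end{lemma}

\begin{proof}
Writing $z'=t^cz^{-1}$, we identify $A$ with the ring of formal sums of monomials $t^\alpha z^n$ with exponents in the pointed cone
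\[
C:=\{(\alpha,n)\in\RR^2\mid\alpha\geq0,\ \alpha+cn\geq0\}.
\]
For $\omega$ in the interior of $C^\vee$ and $f\neq0$, let $v_\omega(f)$ be the minimum of $\omega$ on the support of $f$. Initial forms lie in the domain $\Lambda'[C\cap\ZZ^2]$. Thus $A$ is a domain and $v_\omega$ is additive on products.

Suppose that $ff'=t^e$. The functions $v_\omega(f)$ and $v_\omega(f')$ are concave in $\omega$ and their sum is linear, so both are linear. Let $p$ be a point of the support of $f$ at which some $\omega_0$ attains its minimum. The linear function $\langle\omega,p\rangle-v_\omega(f)$ is nonnegative near $\omega_0$ and vanishes at $\omega_0$, so it is zero. Hence the support of $f$ lies in $p+C$, and $f$ is divisible by the monomial with exponent $p$. The same holds for $f'$ with some exponent $p'$, and $p+p'=(e,0)$. The two cofactors therefore have product one. Uniqueness holds because $v_\omega$ vanishes on units. If $t$ divides $f$, then $p-(1,0)\in C$.
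\end{proof}

\begin{lemma}\label{lem normal form}
Let $h\in R_\Lambda$ be congruent modulo $t$ to a squarefree monomial $g\neq1$. Suppose that $(h,y)$ contains a power of $t$ for every variable $y$ dividing $g$.
\begin{enumerate}
\item We have $h=gU-t^cU'$ for some $c\geq1$ and units $U,U'$.
\item Let $z,z',y,y'$ be distinct variables, let $g=zz'$, and let $f\equiv yy'\pmod t$. Suppose that $(f,h,y)$ and $(f,h,y')$ contain powers of $t$. Then $R_\Lambda/(h)$ and $R_\Lambda/(h,y)$ are domains, and
\[
f=yy'V-t^\alpha z^nV'\qquad\text{in }R_\Lambda/(h),
\]
where $V,V'$ are units, $\alpha>0$ and $\alpha+cn>0$. Moreover, $(\alpha,n)$ is the only pair of integers for which $f$ is a unit multiple of $t^\alpha z^n$ in $R_\Lambda/(h,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $t$ is a prime element of the domain $R_\Lambda/(y)$, the restriction $h|_{y=0}$ is a unit multiple of $t^c$ for some $c\geq1$. Setting all variables in $\cY$ equal to zero shows that $c$ does not depend on $y$. Write $h=gU+h^\flat$, where $h^\flat$ collects the terms not divisible by $g$. Then $U\equiv1\pmod t$. Each term of $h^\flat$ occurs in some $h|_{y=0}$, so $t^c$ divides $h^\flat$. The constant term of the quotient is a unit of $\Lambda$.

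(2) Take $z'U/U'$ as a coordinate in place of $z'$. Then $R_\Lambda/(h)=A[[y,y']]$, with $A$ as in Lemma~\ref{lem annulus}. That lemma also applies to $A[[y]]$ and $A[[y']]$. Let $f_1$, $f_2$ and $f_0$ be the restrictions of $f$ to $y=0$, to $y'=0$, and to $y=y'=0$. The first two divide powers of $t$, and both restrict to $f_0$. Hence $f_k=t^\alpha z^nV_k$ for one pair $(\alpha,n)$, where the units $V_1$ and $V_2$ restrict to $V_0$. Thus $V_1+V_2-V_0$ is a unit. Finally, $f-f_1-f_2+f_0=yy'V$ with $V\equiv1\pmod t$. Since $t$ divides $f_0$, the remaining assertions follow from Lemma~\ref{lem annulus}.
\end{proof}

\subsection{Slope systems}

\begin{definition}\label{def slope}
A \emph{slope system} consists of disjoint finite sets $B_0,B_1,\dots,B_r$ and finitely many inequalities of the following form. The unknowns are integers $n_1,\dots,n_r$, positive rational numbers $c_1,\dots,c_r$, and a positive rational number $c_b$ for each $b\in B_0\cup\dots\cup B_r$. The \emph{terms} are the expressions
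\[
c_a\quad(a\in B_0),
\qquad\qquad
c_b\ \text{ and }\ d_b:=c_i+n_ic_b\quad(b\in B_i,\ 1\leq i\leq r).
\]
Those of the first kind are called \emph{free}. Each inequality is
\begin{equation}\label{eq inequality}
\sum_{\rho\in S}\rho<\sum_{\rho\in T}\rho,
\end{equation}
where $S$ and $T$ are disjoint nonempty sets of terms, and at most one term in $S\cup T$ is not free.
\end{definition}

Thus the points $(c_b,d_b)$ with $b\in B_i$ lie on a line of integral slope $n_i$.

\begin{lemma}\label{lem diophantine}
For every $\Phi\in\ZZ[n_1,\dots,n_r]$ there is a slope system, with $|B_1|\geq2$, such that $n\in\ZZ^r$ extends to a solution if and only if $n\in\ZZ^r_{>0}$ and $\Phi(n)=0$.
\end{lemma}

\begin{proof}
We first allow arbitrary strict homogeneous linear inequalities in the terms, with integer coefficients. Start with one free term $\lambda$ and one element $o_i\in B_i$ for each $i\geq1$. For any further element $b\in B_i$, put $\ell_b:=c_b-c_{o_i}$. Both $\ell_b$ and $n_i\ell_b=d_b-d_{o_i}$ are linear in the terms. For each $i$, add an element $b\in B_i$ and require $\ell_b>0$ and $n_i\ell_b>0$. This forces $n_i>0$.

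Let $\Psi=n_{i_1}\cdots n_{i_k}$ be a monomial. Add new elements $b_l\in B_{i_l}$ and require
\[
\lambda<\ell_{b_1},\qquad n_{i_l}\ell_{b_l}<\ell_{b_{l+1}}\quad(1\leq l<k).
\]
Then $n_{i_k}\ell_{b_k}$ is an upper bound for $\lambda\Psi(n)$, and it can be made arbitrarily close to $\lambda\Psi(n)$. Reversing the inequalities gives a lower bound with the same property. For $k=0$ we use $\lambda$ as either bound.

Write $\Phi=\Phi_+-\Phi_-$, where $\Phi_\pm$ have nonnegative coefficients. For integral $n$, the equation $\Phi(n)=0$ is equivalent to
\[
\Phi_+(n)<\Phi_-(n)+1,\qquad\Phi_-(n)<\Phi_+(n)+1.
\]
Multiply these inequalities by $\lambda$. Then replace each monomial on a left side by an upper bound and each monomial on a right side by a lower bound. The resulting system implies $\Phi(n)=0$. Conversely, a zero $n\in\ZZ^r_{>0}$ extends to a solution with $\lambda=c_i=c_{o_i}=1$ and all $\ell_b>0$. In this solution every term is positive.

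It remains to reach the form \eqref{eq inequality}. In each inequality, move terms so that all coefficients are positive, add $\lambda$ to both sides, and write both sides as sums of terms with repetitions. Replace each occurrence of a term $\rho$ by a new free term $c_a$. Require $\rho<c_a$ if the occurrence is on the left, and $c_a<\rho$ if it is on the right. The new inequalities imply the old ones. A solution of the old system with positive terms extends to the new one, by choosing each $c_a$ close to its term $\rho$.
\end{proof}

\subsection{The monomial datum of a slope system}\label{sub datum}

Fix a slope system. We introduce the following variables, labels and monomials:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l@{\qquad}l@{\qquad}l}
\text{for each}&\text{variables}&\text{labels and monomials}\\ \hline
a\in B_0&y_a,\ y'_a&g_a=y_ay'_a\\
i\in\{1,\dots,r\}&z_i,\ y_i,\ y'_i&g_i=y_iy'_i\\
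b\in B_i,\ i\geq1&z_b,\ w_b&g_b=z_iz_b,\quad g_{\bar b}=z_bw_b.
\end{array}
\]
To each term $\rho$ we attach a set of labels $J_\rho$ and a pair of variables $(y_\rho,y'_\rho)$:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c@{\qquad}c@{\qquad}c}
\rho&c_a&c_b&d_b\\ \hline
J_\rho&\{a\}&\{b\}&\{i,b,\bar b\}\\
(y_\rho,y'_\rho)&(y_a,y'_a)&(z_i,z_b)&(y_i,y'_i).
\end{array}
\]
Distinct terms of one inequality involve disjoint sets of variables, since at most one of them is not free. For each inequality $\kappa=(S,T)$, we add variables $v_\kappa,v'_\kappa$ and labels $\kappa,\bar\kappa$ with
\[
g_\kappa:=v_\kappa\prod_{\rho\in S}y_\rho\prod_{\rho\in T}y_\rho y'_\rho,
\qquad
g_{\bar\kappa}:=v_\kappa v'_\kappa\prod_{\rho\in T}y_\rho y'_\rho .
\]
Finally, for each variable $y$ we add a label $[y]$ with $g_{[y]}:=y$. We call the labels $a,b,\bar b,\kappa,\bar\kappa$ \emph{constant}. The set $\cF$ consists of
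\begin{enumerate}
\item[(F1)] $\{j,[y]\}$, for each constant label $j$ and each variable $y$ dividing $g_j$;
\item[(F2)] $\{i,b,[y_i]\}$ and $\{i,b,[y'_i]\}$, for each $i\geq1$ and $b\in B_i$;
\item[(F3)] $\{\kappa\}\cup\bigcup_{\rho\in T}J_\rho$, for each inequality $\kappa=(S,T)$;
\item[(F4)] $\{\kappa,\bar\kappa\}\cup\bigcup_{\rho\in S}J_\rho$, for each inequality $\kappa=(S,T)$.
\end{enumerate}

\begin{proposition}\label{prop extract}
Let $h$ be a perturbation over $\CC$ which separates every $I\in\cF$. Then the slope system has a solution such that, for all $i\geq1$ and $b\in B_i$,
\begin{equation}\label{eq slope}
h_i\text{ is a unit multiple of }t^{c_i}h_{[z_i]}^{n_i}\text{ in }R/(h_b,h_{[y_i]}).
\end{equation}
\end{proposition}

\begin{proof}
After an automorphism of $R$ which fixes $t$ and is the identity modulo $t$, we may assume that $h_{[y]}=y$ for all $y$. By (F1) and Lemma~\ref{lem normal form}(1), for each constant label $j$ we have
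\[
h_j=g_jU_j-t^{c_j}U'_j
\]
with $c_j\geq1$ and units $U_j,U'_j$. By (F2) and Lemma~\ref{lem normal form}(2), for each $b\in B_i$ we have
\begin{equation}\label{eq line form}
h_i=y_iy'_iV_b-t^{\alpha_b}z_i^{n_b}V'_b\qquad\text{in }R/(h_b).
\end{equation}

The pair $(\alpha_b,n_b)$ depends only on $i$. Indeed, let $b,b'\in B_i$ be distinct, and let $0<x<\min(c_b,c_{b'})$ be rational. Apply Lemma~\ref{lem zeros} to $h_b$ and $h_{b'}$, with
\[
\omega(z_i)=x,\qquad\omega(z_b)=c_b-x,\qquad\omega(z_{b'})=c_{b'}-x,
\]
and with $\omega(y_i)$ large. Computing the order of the image of $h_i$ in two ways gives $\alpha_b+n_bx=\alpha_{b'}+n_{b'}x$. As $x$ varies, the claim follows. We denote the common pair by $(c_i,n_i)$. Then \eqref{eq slope} holds, and $c_i+n_ix>0$ for $0\leq x\leq c_b$. It remains to prove the inequalities \eqref{eq inequality}.

Put $\bfg_j:=g_j$ for constant $j$, and $\bfg_i:=g_iz_i^{-n_i}$ for $1\leq i\leq r$. Let $I$ be of type (F3) or (F4). We claim that
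\begin{equation}\label{eq no weight}
\text{no function }\omega\colon\cY\to\QQ_{>0}\text{ satisfies }\omega(\bfg_j)=c_j\text{ for all }j\in I.
\end{equation}
The $\bfg_j$ with $j\in I$ are multiplicatively independent. To see this, consider in turn the exponents of $v'_\kappa$, $v_\kappa$, $y_i$ and $w_b$ in a relation; the monomials that remain involve disjoint sets of variables. If $i\in I$, then $I$ also contains some $b\in B_i$. We may therefore replace $h_i$ by a lift to $R$ of the right side of \eqref{eq line form}, without changing the ideal $(h_j\mid j\in I)$. When $n_i<0$, we use for this that $t^{c_i}z_i^{n_i}$ is a unit multiple of $t^{c_i+n_ic_b}z_b^{-n_i}$. This replaces $(\bfg_i,c_i)$ by $(\bfg_ig_b^{n_i},c_i+n_ic_b)$, which affects neither the independence nor the conditions on $\omega$. Since $h$ separates $I$, Lemma~\ref{lem zeros} gives \eqref{eq no weight}.

Let $\rho$ be a term. The equations $\omega(\bfg_j)=c_j$, $j\in J_\rho$, have positive solutions in which
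\[
r_\rho:=\omega(y_\rho)+\omega(y'_\rho)
\]
is arbitrarily close to $\rho$, and in which $r_\rho$ is split into two positive rational parts at will. This is clear for $\rho=c_a$ and $\rho=c_b$. For $\rho=d_b$, take
\[
\omega(z_b)=\epsilon,\qquad\omega(z_i)=c_b-\epsilon,\qquad\omega(w_b)=c_{\bar b}-\epsilon
\]
with $\epsilon>0$ small, so that $r_\rho=d_b-n_i\epsilon>0$.

Now fix an inequality $\kappa=(S,T)$. Suppose that $c_\kappa>\sum_T\rho$. Choose such solutions for $\rho\in T$ with $\sum_Tr_\rho<c_\kappa$, and distribute the difference among $v_\kappa$ and the $y_\rho$, $\rho\in S$. Then $\omega(g_\kappa)=c_\kappa$, which contradicts \eqref{eq no weight} for (F3).

Suppose that $c_\kappa<c_{\bar\kappa}+\sum_S\rho$. Choose solutions for $\rho\in S$ with
\[
\theta:=\frac{c_\kappa}{c_{\bar\kappa}+\sum_Sr_\rho}<1,
\qquad\omega(y_\rho)=\theta r_\rho .
\]
Put $\omega(v'_\kappa)=(1-\theta)c_{\bar\kappa}$, and distribute $\theta c_{\bar\kappa}$ among the other variables of $g_{\bar\kappa}$. Then $\omega(g_{\bar\kappa})=c_{\bar\kappa}$ and $\omega(g_\kappa)=c_\kappa$, which contradicts \eqref{eq no weight} for (F4). Hence
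\[
\sum_{\rho\in S}\rho<c_{\bar\kappa}+\sum_{\rho\in S}\rho\leq c_\kappa\leq\sum_{\rho\in T}\rho.
\qedhere
\]
\end{proof}

For the converse we prove a stronger form of separation. We say that a perturbation by polynomials $h_j\in\CC[\cY,t]$ \emph{globally separates} $I$ if the closure of
\[
\{t\neq0,\ h_j=0\text{ for all }j\in I\}\subset\Aff^{\cY}\times\Aff^1
\]
does not meet the hyperplane $t=0$.

\begin{proposition}\label{prop construct}
Suppose that $n\in\ZZ^r_{>0}$ extends to a solution of the slope system. Then there are positive integers $c_j$ such that the perturbation
\[
h_{[y]}=y,\qquad
h_j=g_j-t^{c_j}\quad(j\text{ constant}),\qquad
h_i=y_iy'_i-t^{c_i}z_i^{n_i}\quad(1\leq i\leq r)
\]
globally separates every $I\in\cF$.
\end{proposition}

\begin{proof}
Fix a solution and put $\bar n:=\max n_i$. Choose a rational $\delta>0$ such that $(\bar n+2)\delta$ is smaller than the difference between the two sides of every inequality. Put
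\[
c_{\bar b}=c_{\bar\kappa}:=\delta,\qquad c_\kappa:=2\delta+\sum_{\rho\in S}\rho .
\]
After multiplying $\delta$ and all the $c_j$ by a common denominator, we may assume that they are integers.

Suppose that $I$ is not globally separated. Then the $h_j$, $j\in I$, vanish on an arc $\CC[\cY,t]\to\CC[[s]]$ along which $t$ has finite positive order. Let $\omega$ be the order along this arc, normalised by $\omega(t)=1$. It takes values in $[0,\infty]$ on the variables. For (F1) we would get $t^{c_j}=0$. For (F2) we would get both $z_iz_b\neq0$ and $z_i=0$. So $I$ is of type (F3) or (F4).

If $J_\rho\subset I$, then $\omega(y_\rho y'_\rho)=\rho$, unless $\rho=d_b$. In that case $0\leq\omega(z_b)\leq\delta$, and hence
\[
d_b-\bar n\delta\leq\omega(y_iy'_i)\leq d_b .
\]
For (F3) this gives $c_\kappa=\omega(g_\kappa)\geq\sum_T\rho-\bar n\delta$. For (F4) it gives $c_\kappa\leq\delta+\sum_S\rho$, because $g_\kappa$ divides $g_{\bar\kappa}\prod_Sy_\rho y'_\rho$. Both contradict our choices.
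\end{proof}

\section{Affine terminal Gorenstein toric varieties associated with monomial data}\label{sec toric}

In this section we fix an arbitrary monomial datum, a weight function $\wt\colon\cY\to\ZZ$, a set $I_0\in\cF$ and a label $j_0\in I_0$.

\subsection{The construction}

Add five variables $\xi_1,\dots,\xi_5$ with weights
\[
1,\quad1,\quad-1,\quad-1,\quad-\sum_{y\in\cY}\wt(y),
\]
and five labels $[\xi_k]$ with $g_{[\xi_k]}:=\xi_k$. Denote the enlarged sets by $\cY^+$ and $J^+$. For $I\in\cF$, let $I^+$ be the union of $I$ and the five new labels.

Consider variables $x_{I,j}$ for $I\in\cF$ and $j\in I^+$, and $u_j$ for $j\in J^+$. The torus $\TT:=(\CC^*)^{\cF}$ acts on them as follows. Its $I$-th factor has weight $1$ on $x_{I,j}$ and weight $-1$ on $u_j$ for every $j\in I^+$, and it fixes the other variables. Put
\[
Z:=\Spec\CC[x,u]^{\TT},
\qquad
q_j:=u_j\prod_{I:\,j\in I^+}x_{I,j}\in\CC[Z].
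\]
An invariant monomial involves one of the $x_{I,j}$ if and only if it involves some $u_j$ with $j\in I^+$. These monomials span an ideal $\cJ_I\subset\CC[Z]$. Let $Z_I$ be its zero set, and put $Z^\circ:=Z\setminus\bigcup_IZ_I$.

\begin{lemma}\label{lem Z}
The smooth locus of $Z$ is $Z^\circ$. Over $Z^\circ$, the quotient map is a principal $\TT$-bundle.
\end{lemma}

\begin{proof}
The torus acts freely on the open set where none of the vectors $(x_{I,j})_{j\in I^+}$ vanishes. The quotient $\widetilde Z$ is a vector bundle over $\prod_I\mathbb P^{|I^+|-1}$ whose dual is globally generated. Hence the map from $\widetilde Z$ to its affinisation $Z$ is proper and surjective. The preimage of $Z^\circ$ in $\Spec\CC[x,u]$ lies in this open set. So it is a principal bundle over $Z^\circ$, and $\widetilde Z\to Z$ is an isomorphism over $Z^\circ$. In particular, $Z^\circ$ is smooth.

The preimage of $Z_I$ in $\widetilde Z$ is $\{u_j=0\mid j\in I^+\}$, which has codimension $|I^+|\geq2$. On this set no invariant depends on $(x_{I,j})_j$, so all fibres over $Z_I$ have positive dimension. By the first purity theorem, $Z$ is singular at every point of $Z_I$.
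\end{proof}

We now define
\[
W:=Z\times\Aff^{\cY^+},
\qquad
X:=\{g_j-q_j=0\mid j\in J^+\}\subset W .
\]
Extend $\wt$ by giving $x_{I_0,j_0}$ weight one and the other $x_{I,j}$ weight zero, and by choosing $\wt(u_j)$ so that $\wt(q_j)=\wt(g_j)$. This defines an action of $\CC^*$ on $W$ which preserves $X$. For $m\geq1$, let $\mu_m\subset\CC^*$ be the group of $m$-th roots of unity, and put
\[
X_m:=X/\mu_m .
\]
Once $m$ is fixed, the weight of a function means its character under $\mu_m$, and $t$ has weight zero.

To describe the polytope of $X_m$, let
\[
N:=\bigoplus_{I\in\cF}\ZZ^{I^+}/\ZZ(1,\dots,1),
\]
with dual lattice $M$, and let $e_{I,j}\in N$ be the classes of the standard basis vectors. For $j\in J^+$ and $y\in\cY^+$, put
\[
Q_j:=\conv\bigl(\{0\}\cup\{e_{I,j}\mid I\in\cF,\ j\in I^+\}\bigr),
\qquad
P_y:=\sum_{j:\,y\mid g_j}Q_j .
\]
Let $\widetilde N:=N\oplus\ZZ^{\cY^+}$, and denote the standard basis of the second summand by $(\varepsilon_y)$. Let $R^*$ be the sum of the coordinates on that summand. Define
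\[
P:=\conv\bigcup_{y\in\cY^+}\bigl(P_y\times\{\varepsilon_y\}\bigr),
\qquad
\gamma:=\Bigl(e_{I_0,j_0},\sum_{y\in\cY^+}\wt(y)\varepsilon_y\Bigr),
\qquad
\widetilde N_m:=\widetilde N+\ZZ\,\frac{\gamma}{m}.
\]

\begin{proposition}\label{prop terminal}
For every $m\geq1$, the polytope $P$ is empty with respect to $\widetilde N_m$, and $X_m$ is the associated affine terminal Gorenstein toric variety. Moreover, $X$ is flat over $\Aff^{\cY^+}$ and has codimension $|J^+|$ in $W$, and $Z$ is a Gorenstein toric variety.
\end{proposition}

\begin{proof}
The $\TT$-invariant Laurent monomials are the $x^\nu q^{k}$ with $\nu\in M$ and $k\in\ZZ^{J^+}$. Such a monomial is regular exactly when $k_j\geq0$ and $k_j+\nu_{I,j}\geq0$ for all indices, that is, when $k_j\geq\eta_{Q_j}(\nu)$ for all $j$. Thus $Z$ is the Gorenstein toric variety of the Cayley polytope of the $Q_j$. The ring $\CC[Z]$ is free over $\CC[q]$, with basis
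\begin{equation}\label{eq basis}
x^\nu\prod_jq_j^{\eta_{Q_j}(\nu)},\qquad\nu\in M.
\end{equation}
Substituting $q_j=g_j$ gives
\[
\CC[X]=\bigoplus_{\nu\in M}\CC[\cY^+]\cdot x^\nu\prod_yy^{\eta_{P_y}(\nu)} .
\]
This proves the assertions on flatness and codimension. It also identifies $\CC[X]$ with the semigroup algebra of the dual of the cone over $P$. Since no $g_j$ equals $1$, the polytope $P$ spans the hyperplane $(R^*=1)$. The group $\CC^*$ acts through the cocharacter $\gamma$, so $X_m$ is given by the same cone and the lattice $\widetilde N_m$. The weights of the variables in $\cY^+$ sum to zero, so $R^*$ is integral on $\widetilde N_m$.

Every point of $P\cap\widetilde N$ lies in one of the faces $P_y\times\{\varepsilon_y\}$. Each $I^+$ contains a label $[\xi_k]$ with $\xi_k\neq y$. Hence the vectors $e_{I,j}$ with $y\mid g_j$ form part of a basis of $N$. Therefore $P_y$ is a product of unimodular simplices, and its lattice points are vertices.

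Finally, suppose that a point of $P$ lies in $\widetilde N+k\gamma/m$ with $0<k<m$. Its coordinates in $\RR^{\cY^+}$ are nonnegative. Those at $\xi_1,\dots,\xi_4$ are at least $k/m$, $k/m$, $1-k/m$ and $1-k/m$. Thus $R^*\geq2$ at this point, which is impossible.
\end{proof}

\subsection{The deformations}

Fix $m\geq1$. Let $W^\circ$ be the set of points of $Z^\circ\times\Aff^{\cY^+}$ with trivial stabiliser in $\mu_m$, and put $X^\circ:=X\cap W^\circ$.

By Proposition~\ref{prop terminal}, $X$ is a complete intersection in the Cohen--Macaulay variety $W$. Hence any lifts $F_j$ of its equations $g_j-q_j$ over a local Artinian algebra define a flat deformation of $X$. If $F_j$ has weight $\wt(g_j)$ for each $j$, taking $\mu_m$-invariants gives a deformation of $X_m$. We call such deformations of $X_m$ \emph{embedded}.

\begin{lemma}\label{lem tangent}
Every first-order deformation of $X_m$ is embedded.
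\end{lemma}

\begin{proof}
We first show that $X\setminus X^\circ$ has codimension at least four in $X$. Points with nontrivial stabiliser satisfy $\xi_1=\dots=\xi_4=0$, and this locus has codimension four by flatness. If the $I$-th component of $\nu\in M$ is nonzero, then the monomial \eqref{eq basis} lies in $\cJ_I$. Hence the characters of $X$ which do not vanish identically on a torus orbit over $Z_I$ lie in a sublattice of corank $|I^+|-1\geq4$. Such an orbit has codimension at least four.

Consequently, every maximal Cohen--Macaulay sheaf $\mathcal M$ on $X$ satisfies
\begin{equation}\label{eq depth}
H^0(X^\circ,\mathcal M)=H^0(X,\mathcal M),
\qquad H^1(X^\circ,\mathcal M)=H^2(X^\circ,\mathcal M)=0.
\end{equation}
By Lemma~\ref{lem Z}, there is an Euler sequence
\[
0\longrightarrow\cO_{Z^\circ}^{\oplus\cF}\longrightarrow\bigoplus_D\cO_{Z^\circ}(D)\longrightarrow T_{Z^\circ}\longrightarrow0,
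\]
where $D$ runs over the toric prime divisors defined by the variables $x_{I,j}$ and $u_j$. Since $Z$ and $D$ are Cohen--Macaulay, $\cO_Z(-D)$ is maximal Cohen--Macaulay. So is its dual $\cO_Z(D)$, because $Z$ is Gorenstein. This property is preserved by pulling back to $W$ and restricting to the complete intersection $X$. Thus \eqref{eq depth} gives
\[
H^1(X^\circ,T_W|_{X^\circ})=0.
\]
The conormal sequence of $X^\circ$ in the smooth variety $W^\circ$ now shows that the map
\[
\CC[X]^{\oplus J^+}=H^0(X^\circ,N_{X^\circ/W^\circ})\longrightarrow\Ext^1(\Omega_{X^\circ},\cO_{X^\circ})=T^1_{X^\circ}
\]
is surjective. It remains surjective on $\mu_m$-invariants. The invariant sections of the normal bundle are the tuples whose $j$-th entry has weight $\wt(g_j)$. The invariant part of the target is $T^1_{X^\circ/\mu_m}$, since $\mu_m$ acts freely on $X^\circ$.

Hence every first-order deformation of $X_m$ agrees with an embedded one over $X^\circ/\mu_m$. Since $X_m$ is affine and has depth at least two along the complement, each of the two deformations is recovered by taking global sections over $X^\circ/\mu_m$. They are therefore isomorphic.
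\end{proof}

\begin{proposition}\label{prop embedded}
The variety $X_m$ is unobstructed. Every complete local Noetherian flat $\CC[[t]]$-algebra with special fibre $\widehat\cO_{X_m,0}$ is isomorphic to $\widetilde\cB^{\mu_m}$, where
\begin{equation}\label{eq B}
\widetilde\cB=\widehat\cO_{W,0}[[t]]/(F_j\mid j\in J^+),
\qquad F_j\equiv g_j-q_j\pmod t,
\end{equation}
and $F_j$ has weight $\wt(g_j)$.
\end{proposition}

\begin{proof}
We use the usual induction over small extensions, as in \cite[Section~5]{FZ26}. Let $A'\to A$ be a small extension with kernel $\CC\epsilon$. Consider a deformation over $A'$ whose restriction to $A$ is identified with an embedded one. Lift the equations of the latter to equations $F_j$ over $A'$ of the same weights. The two liftings differ by an element of $T^1_{X_m}$. By Lemma~\ref{lem tangent}, this element is given by functions $G_j$ of weight $\wt(g_j)$. The equations $F_j+\epsilon G_j$ then define the given deformation, compatibly with the identification over $A$.

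Thus all infinitesimal deformations are embedded, and they lift because their equations do. The surjection onto $T^1_{X_m}$ in Lemma~\ref{lem tangent} is a map of finite $\CC[X_m]$-modules, so it stays surjective after completion at $0$. The same induction therefore applies to $\widehat\cO_{X_m,0}$ over the rings $\CC[t]/(t^k)$. Passing to the limit gives the second assertion.
\end{proof}

\subsection{The smoothings}

Let $\Lambda:=\CC[\tau]$, where $\tau$ has weight one.

\begin{proposition}\label{prop necessary}
Suppose that $(X_m,0)$ has a formal smoothing. Then there are perturbations $h$ over $\CC$ and $h'$ over $\Lambda$ with the following properties:
\begin{enumerate}
\item $h$ separates every $I\in\cF$;
\item $h'$ separates every $I\in\cF$ containing $j_0$, and $h'_j$ has weight $\wt(g_j)$ for every $j\in J$;
\item $h'_{j_0}|_{\tau=1}$ is a unit multiple of $h_{j_0}$, and $h'_j|_{\tau=1}\equiv h_j\pmod{h_{j_0}}$ for every $j\in J$.
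\end{enumerate}
\end{proposition}

\begin{proof}
Write the formal smoothing as $\cB=\widetilde\cB^{\mu_m}$, as in \eqref{eq B}. The local ring $\widetilde\cB$ is normal, since $t$ is a nonzerodivisor and $\widehat\cO_{X,0}$ is normal. The map $\Spec\widetilde\cB\to\Spec\cB$ is \'etale outside the locus $\xi_1=\dots=\xi_4=0$, which has codimension four. By the second purity theorem, $\widetilde\cB[1/t]$ is regular.

The $F_j$ form a regular sequence. A Noetherian local ring is regular if its quotient by a regular sequence is regular. So $\widehat\cO_{W,0}[[t]]$ is regular at every prime of $\widetilde\cB[1/t]$. Regularity descends along flat local homomorphisms, so by Lemma~\ref{lem Z} no such prime contains $\cJ_I$. Hence
\begin{equation}\label{eq avoid}
\cJ_I\widetilde\cB\text{ contains a power of }t\qquad\text{for every }I\in\cF.
\end{equation}

Substitute $\tau$ for $x_{I_0,j_0}$, substitute $1$ for the other $x_{I,j}$, and substitute $0$ for the five variables $u_{[\xi_k]}$. Every nonconstant monomial in $\CC[Z]$ involves some $u_j$. We therefore obtain a $\mu_m$-equivariant homomorphism
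\[
\widehat\cO_{W,0}[[t]]\longrightarrow\Lambda[[(u_j)_{j\in J},\cY^+,t]],
\]
which maps $\cJ_I$ into $(u_j\mid j\in I)$. Write $u:=u_{j_0}$. Modulo $t$, the images of the equations are
\[
F_{[\xi_k]}\equiv\xi_k,\qquad
F_j\equiv g_j-u_j\quad(j\in J\setminus\{j_0\}),\qquad
F_{j_0}\equiv g_{j_0}-\tau u .
\]
By the formal implicit function theorem, the equations other than $F_{j_0}$ can be solved uniquely for the $\xi_k$ and the $u_j$, $j\neq j_0$. Let $\phi_j\in R_\Lambda[[u]]$ be the solution for $u_j$, and let $F\in R_\Lambda[[u]]$ be the result of substituting the solutions in $F_{j_0}$. Then
\[
\phi_j\equiv g_j,\qquad F\equiv g_{j_0}-\tau u\pmod t .
\]
By uniqueness, $\phi_j$ has weight $\wt(g_j)$ and $F$ has weight $\wt(g_{j_0})$. Put $\phi_{j_0}:=u$. By \eqref{eq avoid},
\begin{equation}\label{eq slice}
(F)+(\phi_j\mid j\in I)\subset R_\Lambda[[u]]\text{ contains a power of }t\qquad\text{for every }I\in\cF.
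\end{equation}

We specialise in two ways. First set $\tau=1$. Then $F$ is a unit multiple of $h_{j_0}-u$ for a unique $h_{j_0}\in R$, which is congruent to $g_{j_0}$ modulo $t$. Let $h_j$ be the value of $\phi_j$ at $\tau=1$, $u=h_{j_0}$. Next, leave $\tau$ free and put
\[
h'_{j_0}:=F|_{u=0},\qquad h'_j:=\phi_j|_{u=0}\quad(j\neq j_0).
\]
Properties (1) and (2) follow from \eqref{eq slice}, and (3) holds by construction.
\end{proof}

\begin{proposition}\label{prop sufficient}
Let $h$ be a perturbation by polynomials which globally separates every $I\in\cF$, and suppose that $h_j$ has weight $\wt(g_j)$ for every $j\in J$. If $m>1$, suppose also that there are a variable $z$ of weight one and a label $j_1\in I_0\setminus\{j_0\}$ such that $\wt(g_{j_1})=0$ and $(h_{j_0}h_{j_1})|_{z=0}$ is a power of $t$. Then $X_m$ has a smoothing.
\end{proposition}

\begin{proof}
Put $h_{[\xi_k]}:=\xi_k$ and $F^0_j:=h_j-q_j$ for $j\in J^+$. Let $\Sigma$ be the set of common zeros of the $F^0_j$ in $(W\setminus W^\circ)\times\CC^*$.

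No point of $\Sigma$ has nontrivial stabiliser. Indeed, for $m>1$ the function
\[
\vartheta:=q_{j_1}\,x_{I_0,j_0}/x_{I_0,j_1}\in\CC[Z]
\]
has weight one and divides $q_{j_0}q_{j_1}$. At a point with nontrivial stabiliser, both $\vartheta$ and $z$ vanish. On $\Sigma$ we have $q_{j_0}q_{j_1}=h_{j_0}h_{j_1}$, so this would force $t=0$.

Hence every point of $\Sigma$ lies over some $Z_I$, where $h_j=q_j=0$ for all $j\in I$. By global separation, the closure of $\Sigma$ in $W\times\Aff^1$ does not meet $t=0$. Let $\cJ$ be the ideal of $W\setminus W^\circ$. By the Nullstellensatz, the ideal $(F^0_j)+\cJ$ of $\CC[W][t]$ contains $t^e(1+tf)$ for some $e$ and $f$.

Since $\mu_m$ acts freely on $W^\circ$, for each $j\in J^+$ there is a finite-dimensional space $L_j\subset\CC[W]$ of functions of weight $\wt(g_j)$ with no common zero on $W^\circ$. For $H=(H_j)\in L:=\prod_jL_j$, put
\[
F_j:=F^0_j+t^{e+1}H_j .
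\]
These equations define an affine bundle over $W^\circ\times\CC^*$ inside $W^\circ\times\CC^*\times L$. By generic smoothness, its projection to $\CC^*\times L$ is smooth over a dense open set. Fix $H$ such that $(t,H)$ lies in this set for all but finitely many $t$. Let $C\subset\Aff^1$ be the complement of the nonzero exceptional values.

The ideal $(F_j)+\cJ$ contains $t^e(1+tf')$ for some $f'$. Let $\cX\subset W\times C$ be the locally closed subscheme where all $F_j$ vanish and all $\mu_m$-translates of $1+tf'$ are nonzero. It is affine and $\mu_m$-invariant, and its fibre over $0$ is $X$. Along this fibre it is flat over $C$, because $X$ is a complete intersection in $W$. The rest of $\cX$ lies in $W^\circ\times C$ and is smooth over $C$. Thus $\mu_m$ acts freely on all the other fibres, and $\cX/\mu_m\to C$ is a smoothing of $X_m$.
\end{proof}

\begin{example}\label{ex path two}
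For the datum of Example~\ref{ex path} and $m=1$, the variety $X$ has dimension $16$. It is smoothable by Proposition~\ref{prop sufficient}, since the ideal
\[
(y_1y_2-t,\ y_2y_3-t^3,\ y_3y_4-t)
\]
contains $t^2(1-ty_1y_4)$. On the other hand, the equations $q_j=g_j-\lambda_jt$ and $q_{[\xi_k]}=\xi_k$, with general constants $\lambda_1,\lambda_2,\lambda_3$, do not define a smoothing. By Lemma~\ref{lem zeros}, this family contains an arc through the origin which has $t\neq0$ and lies over the singular point $0\in Z$.
\end{example}

\section{Undecidability of smoothability}\label{sec main}

\begin{theorem}\label{th main}
Let $E\subset\ZZ_{>0}$ be recursively enumerable. There are an affine toric variety $X$ and a subgroup $\CC^*$ of its torus such that, for every $m\geq1$, the quotient $X_m=X/\mu_m$ is an unobstructed affine terminal Gorenstein toric variety, and the following are equivalent:
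\begin{enumerate}
\item $X_m$ has a smoothing;
\item $(X_m,0)$ has a formal smoothing;
\item $m$ divides an element of $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\Phi$ as in Theorem~\ref{th DPRM}. Take the slope system of Lemma~\ref{lem diophantine} and its monomial datum from Subsection~\ref{sub datum}. Choose distinct elements $j_0,j_1\in B_1$, and add to $\cF$ the set
\[
I_0:=\{j_0,j_1,[z_1]\}.
\]
It contains the set $\{j_0,[z_1]\}$ of type (F1), so it imposes no new condition on perturbations. Define
\[
\wt(z_1)=1,\qquad\wt(z_b)=-1,\quad\wt(w_b)=1\quad(b\in B_1),
\]
and, for every inequality $\kappa=(S,T)$,
\[
\wt(v'_\kappa)=-\wt(v_\kappa)=\sum_{\rho\in S}\wt(y_\rho).
\]
All other variables have weight zero. Then $\wt(g_j)=0$ for every constant label $j$ and for $j=1,\dots,r$. Let $X$ and $X_m$ be the varieties constructed from these data in Section~\ref{sec toric}. They are terminal, Gorenstein and unobstructed by Propositions~\ref{prop terminal} and~\ref{prop embedded}. We saw in Subsection~\ref{sub smoothings} that (1) implies (2).

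Assume (3). Choose a zero $n\in\ZZ^r_{>0}$ of $\Phi$ with $m\mid n_1$, and let $h$ be the perturbation of Proposition~\ref{prop construct}. Since $z_1^{n_1}$ is $\mu_m$-invariant, every $h_j$ has weight $\wt(g_j)$. Moreover,
\[
(h_{j_0}h_{j_1})|_{z_1=0}=t^{c_{j_0}+c_{j_1}}.
\]
Proposition~\ref{prop sufficient} gives (1).

Assume (2), and take $h$ and $h'$ as in Proposition~\ref{prop necessary}. By Proposition~\ref{prop extract}, the perturbation $h$ gives a solution of the slope system satisfying \eqref{eq slope}. By Lemma~\ref{lem diophantine}, we have $n_1\in E$. It remains to show that $m$ divides $n_1$.

The perturbation $h'$ separates the sets of types (F1) and (F2) which contain $j_0$. We may therefore apply Lemma~\ref{lem normal form} over $\Lambda=\CC[\tau]$, with the $h'_{[y]}$ as coordinates. In the domain
\[
A:=R_\Lambda/(h'_{j_0},h'_{[y_1]})
\]
we obtain
\begin{equation}\label{eq final}
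h'_1=t^\alpha\,(h'_{[z_1]})^k\,V
\end{equation}
for some integers $\alpha,k$ and a unit $V$. By Proposition~\ref{prop necessary}(3), setting $\tau=1$ gives a homomorphism $A\to R/(h_{j_0},h_{[y_1]})$ which sends each $h'_j$ to $h_j$. Apply it to \eqref{eq final}, after clearing the denominator if $k<0$. Comparison with \eqref{eq slope} and the uniqueness in Lemma~\ref{lem normal form}(2) give $k=n_1$.

The group $\mu_m$ acts on $A$. The elements $h'_1$ and $t$ have weight zero, and $h'_{[z_1]}$ has weight one. Since $A$ is a domain, \eqref{eq final} shows that $V$ has weight $-n_1$. The image of $V$ under the equivariant map
\[
A\longrightarrow A/(\cY,t)=\CC[\tau]
\]
is a unit. It is thus a nonzero constant, and has weight zero. Hence $m\mid n_1$, which proves (3).
\end{proof}

\begin{corollary}\label{cor undecidable}
There is an integer $d_0$ with the following property. For each $d\geq d_0$, no algorithm decides, given the vertices of an empty lattice polytope $P$ of dimension $d-1$, whether $X_P$ has a smoothing. The polytopes of this kind for which $X_P$ has no smoothing do not even form a recursively enumerable set. The same holds for smoothings of the analytic germ $(X_P,0)$ and for formal smoothings.
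\end{corollary}

\begin{proof}
Let $K\subset\ZZ_{>0}$ be recursively enumerable but not recursive, and let $E$ consist of the $k$-th primes for $k\in K$. Apply Theorem~\ref{th main}, and put $d_0:=\dim X$. For a prime $m$, the variety $X_m$ is smoothable, in any of the three senses, exactly when $m\in E$. By Proposition~\ref{prop terminal}, its polytope is computed from $m$ by expressing the vertices of a fixed polytope in a basis of $\widetilde N_m$. An enumeration of the nonsmoothable cases would therefore enumerate the complement of $K$, which is impossible.

To raise the dimension by one, add to the monomial datum a variable $y$ of weight zero and a label $[y]$ which belongs to no member of $\cF$. This changes none of the arguments.
\end{proof}

\end{document}
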